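\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}\newcommand{\fg}{\mathfrak{g}}\newcommand{\ft}{\mathfrak{t}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\End}{\mathrm{End}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tr}{\mathrm{tr}}\newcommand{\Frob}{\mathrm{Frob}}\newcommand{\Fil}{\mathrm{Fil}}
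\newcommand{\Vb}{\overline{V}}\newcommand{\Qpb}{\overline{\Q}_p}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainThm}{Theorem}\renewcommand{\themainThm}{\Alph{mainThm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}\newtheorem{de}[thm]{Definition}

\title[A logarithmic bound for Selmer groups]{A logarithmic bound for Selmer groups of conjugate-symplectic motives of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an imaginary quadratic field, and let $V$ be the $p$-adic Galois representation of weight $-1$ attached to a regular conjugate-symplectic cuspidal representation of $\GL_n(\A_K)$, where $n\ge2$. We prove that the mod $p$ Selmer group of $V$ has dimension at most $9(4n+1)\log p$ when $p$ is large and split in $K$. We assume that the residual representation is generic and, for even $n$, a condition on local root numbers. The order of vanishing of the $L$-function is arbitrary, and no Euler system is used. In particular, for each odd symmetric power of an elliptic curve over $\Q$ with a multiplicative prime, the Selmer corank and the $p$-rank of the Tate--Shafarevich group are $O(\log p)$ on a set of primes of density one. The proof shows that a Selmer group of dimension $r$ forces exponentially many congruent automorphic forms on a definite unitary group in $n+2$ variables.
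\end{abstract}
\maketitle

\section{Introduction}

We fix an imaginary quadratic field $K$, a complex conjugation $c$, and an integer $n\ge2$. Let $\Pi$ be a cuspidal automorphic representation of $\GL_n(\A_K)$ with $\Pi^c\cong\Pi^\vee$. We assume that its parameter at infinity is $\bigoplus_i(z/\bar z)^{a_i}$ with distinct $a_i\in\frac12+\Z$. For each prime $p$ and each isomorphism $\mathbb C\cong\Qpb$, there is an associated $n$-dimensional representation $V$ of $G_K$. We normalize it to have weight $-1$, so that $V^c\cong V^\vee(1)$. Let $\Vb$ be its semisimplified reduction.

Let $T\subset V$ be a stable lattice over a coefficient ring with uniformizer $\varpi$. The Bloch--Kato conjectures predict that the corank of the Selmer group $\Sel(K,V/T)$ is $\mathrm{ord}_{s=1/2}L(s,\Pi)$. The dimension of $\Sel(K,V/T)[\varpi]$ is also expected to be bounded as $p$ varies. Euler systems give upper bounds when the analytic rank is at most one. In higher rank, Kolyvagin's conjecture identifies the Selmer corank of an elliptic curve with an order of vanishing of derived Heegner classes; see \cite{Kol,Zha,BCGS} and, at non-ordinary primes, the work of Lei--Zhao \cite{LZ}. It does not say how large either quantity can be, and for general $\Pi$ there are no Heegner classes. Classical descent gives only a bound by a power of $p$.

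We prove a bound which is logarithmic in $p$, in every dimension and every analytic rank. Our hypothesis on $\Pi$ is
\begin{equation}\tag{sgn.}\label{sgn}
\text{either $n$ is odd, or }\ \prod_{w}\epsilon(1/2,\Pi_w,\psi_w)=-1 .
\end{equation}
Here $w$ runs over the finite places of $K$ lying above a non-split prime $\ell$, and $\psi_w$ is any non-trivial character of $K_w/\Q_\ell$. Write $\omega$ for the mod $p$ cyclotomic character. We impose three conditions on $p$.

\smallskip
\noindent\textbf{(Im)}\; The image $\Gamma$ of $G_{K(\mu_p)}$ in $\GL(\Vb)$ is absolutely irreducible. Every non-zero $\Gamma$-submodule of $\End(\Vb)$ has a non-zero vector fixed by some $\gamma\in\Gamma$ whose $n$ eigenvalues are distinct and different from $1$.

\smallskip
\noindent\textbf{(loc)}\; If $\Pi_w$ is ramified, then $\Vb$, $\Vb(1)$ and $\End(\Vb)(1)$ have no $G_{K_w}$-invariants.

\smallskip
\noindent\textbf{(dist)}\; For $w\mid p$, none of $1,\omega,\omega^2$ is a constituent of $\Vb|_{G_{K_w}}$. If $n>2$ and the Hodge--Tate weights of both $\Q_p$ and $\Q_p(1)$ occur in $V$, then $V$ is ordinary at $w$.
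\smallskip

\begin{mainThm}\label{thmA}
Assume \eqref{sgn}, and let $S$ be a finite set of primes outside which $K$ and $\Pi$ are unramified. There is a constant $p_0=p_0(K,\Pi,S)$ with the following property. If $p>p_0$ splits in $K$ and \textup{(Im)}, \textup{(loc)} and \textup{(dist)} hold, then
\[
\dim H^1(G_{K,S\cup\{p\}},\Vb)\le 9(4n+1)\log p .
\]
Hence the same bound holds for $\dim\Sel(K,V/T)[\varpi]$ and for $\dim H^1_f(K,V)$.
\end{mainThm}

For symmetric powers of modular forms, the hypotheses can be checked. For a newform $f$ of weight $k$ and a prime $\lambda\mid p$ of its Hecke field, let $V_{f,\lambda}$ be the attached representation, twisted to have cyclotomic determinant.

\begin{mainThm}\label{thmB}
Let $f$ be a newform of even weight $k\ge2$ on $\Gamma_0(N_0)$, and suppose that a prime $\ell_0$ divides $N_0$ exactly once. Let $n\ge 2$ be even and put $V=(\Sym^{n-1}V_{f,\lambda})(1-n/2)$. Choose $K$ in which $\ell_0$ is inert and the other primes dividing $N_0$ split. Let $p$ be a sufficiently large prime that splits in $K$. Assume that $a_p(f)^3\not\equiv1\bmod\lambda$ if $k\le4$, and that $a_p(f)\not\equiv0\bmod\lambda$ if $k=2$ and $n>2$. Then
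\[
\dim\Sel(\Q,V/T)[\varpi]\le 9(4n+1)\log p .
\]
\end{mainThm}

\begin{cor}\label{cor:density}
Let $f$ and $n$ be as in Theorem~\ref{thmB}. If $k\ge6$, or if $f$ corresponds to an elliptic curve, then the bound of Theorem~\ref{thmB} holds for all $\lambda$ above a set of primes $p$ of density one.
\end{cor}

\begin{rem}
Non-ordinary primes are allowed in Theorem~\ref{thmB} when $n=2$ or $k\ge4$. For an elliptic curve $E$ satisfying the hypotheses of \cite{LZ}, the Heegner point Kolyvagin system vanishes to order $\max\{r^+,r^-\}-1$, where $r^\pm$ are the Selmer coranks of $E$ and of its twist by the Heegner field. If $E$ has a multiplicative prime, this order is therefore less than $81\log p$ outside a set of primes of density zero.
\end{rem}

\begin{rem}
We do not obtain a bound independent of $p$, or the finiteness of any Tate--Shafarevich group. We use the classification of automorphic representations of unitary groups \cite{Mok,CZ}. The last of the results on which that classification rests are proved in the preprints \cite{AGIKMS,HD}.
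\end{rem}

\subsection{Strategy}
Hypothesis \eqref{sgn} gives a theta lift of $\Pi$ to a definite unitary group in $n+2$ variables, with residual representation $\omega\oplus\Vb\oplus1$. We pass to congruent forms having a certain cuspidal type at $p$. These forms lie in a space of dimension $O(p^{4n+1})$. Because $K$ has only finitely many units, the type forces $p$ into the reducibility ideal of their Hecke algebra.

We then patch. The off-diagonal Selmer groups cannot be removed by our Taylor--Wiles primes, so they give generators and relations for the patched Hecke algebra. The leading terms of the relations are triple cup products. We choose the Taylor--Wiles primes so that these products form a \emph{generic} alternating $r\times r$ matrix $\mathbf M$, where $r$ is essentially the dimension to be bounded (Theorem~\ref{thm:generic}). The patched algebra is then at least as singular as the variety $\mathbf Mx=0$, whose multiplicity is exponential in $r$. That multiplicity is at most the dimension of the original space of forms. No automorphy lifting theorem is needed in this argument.

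\subsection{Related work}
The closest earlier result that we have found in the literature is due to Coates--Liang--Sujatha \cite{CLS1,CLS2}. For a CM elliptic curve over $\Q$ of any rank, they bound the $p^\infty$-Selmer corank by $(1/2+\epsilon)p$ at large ordinary primes, using the size of $L$-values. The converse theorem announced in \cite{OAI} concerns corank at most one, as do the higher-dimensional results of \cite{LTXZZ}.

Deforming a non-tempered form whose existence is forced by a root number is the method of Bella\"iche--Chenevier \cite{BC} and Skinner--Urban \cite{SU}, who use it to construct Selmer classes. We take from \cite{BC} both generalized matrix algebras and the use of the finiteness of $\cO_K^\times$. Patching is due to Taylor--Wiles, and we follow \cite{CHT}. Cuspidal types produce Eisenstein congruences, at a prime other than $p$, in the work of Lang--Wake \cite{LW}. Our triple products are analogues of the tame height pairings of Mazur--Tate \cite{MaT}. An exponential relation between ranks and congruences is the subject of Watkins' conjecture at $p=2$; see \cite{Dum}.

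\section{Automorphic forms on a definite unitary group}\label{sec:aut}

In this section we construct the Hecke modules that will be patched. Their properties are collected in Proposition~\ref{prop:hecke}.

\subsection{Conventions}
The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$ and corresponds to $|\cdot|$. We write $G_w=G_{K_w}$. The representation $V$ corresponds to $\Pi\otimes|\cdot|^{1/2}$. For every representation of the kind fixed in the introduction, all local components are tempered and local-global compatibility holds at all finite places \cite{Car1,Car2}. By \cite{BCsign}, there is a perfect \emph{symmetric} pairing on $V$ with
\begin{equation}\label{eq:pairing}
\langle gx,\,cgc\,y\rangle=\varepsilon(g)\langle x,y\rangle\qquad(g\in G_K).
\end{equation}
Under (Im), the same holds for $\Vb$.

Put $m=n+2$. Fix a unitary Hecke character $\mu$ of $K$ whose restriction to $\A_\Q^\times$ is the $n$-th power of the quadratic character of $K$, with $\mu=1$ if $n$ is even.

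Let $h_K$ be the class number. For an ideal $\mathfrak a$ with $\mathfrak a^{h_K}=(x)$, set $\chi_0(\mathfrak a)=(x/\bar x)^{\#\cO_K^\times}$. This is an unramified Hecke character, trivial on $\A_\Q^\times$ and at every non-split finite place. It descends to $\mathrm U(1)$, so we can twist representations of unitary groups by it.

\subsection{A theta lift}
\begin{prop}\label{prop:theta}
Assume \eqref{sgn}. After possibly inverting $\chi_0$, there is a definite unitary group $G$ in $m$ variables with the following property. For each large integer $e$, with $\chi=\chi_0^e$, there is an automorphic representation $\sigma$ of $G(\A)$ such that:
\begin{enumerate}
\item[(i)] $\sigma_\infty$ has the infinitesimal character of $(\Pi\boxplus\chi|\cdot|^{1/2}\boxplus\chi|\cdot|^{-1/2})\otimes\mu$;
\item[(ii)] at a split place $w$, $\sigma_w\otimes\mu_w^{-1}$ is induced from the representation $\Pi_w\otimes(\chi_w\circ\det)$ of $\GL_n\times\GL_2$;
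\item[(iii)] at a non-split prime $\ell$, $\sigma_\ell$ is independent of $e$ and embeds in $\mu_\ell|\cdot|^{-1/2}\rtimes\pi'_\ell$ for some representation $\pi'_\ell$ of a unitary group in $n$ variables.
\end{enumerate}
\end{prop}
\begin{proof}
If $n$ is even, choose a non-split prime $\ell_1$ at which the root number is $-1$. The parameter of $\Pi$ at $\ell_1$ is then not of the form $\phi\oplus\phi^{c,\vee}$, so its packet is non-empty on both unitary groups in $n$ variables. Choose a definite skew-hermitian space $\mathbf W$ of dimension $n$ whose unitary group is quasi-split at all finite places, except possibly $\ell_1$ when $n$ is even. By the multiplicity formula for generic parameters \cite[Theorem 2.6]{CZ}, there is an automorphic representation $\pi_0$ of $\mathrm U(\mathbf W)$ with parameter $\Pi\otimes\mu$. Put $\pi=\pi_0\otimes\chi^{-1}$.

We use theta lifts normalized as in \cite{GI}, with both splitting characters equal to $\mu$. At a non-split prime $\ell$, the representation $\pi_\ell=\pi_{0,\ell}$ has a non-zero lift $\pi'_\ell$ to exactly one hermitian space $\mathbf V'_\ell$ of dimension $n$. The product of the signs of $\mathbf V'_\ell$ and $\mathbf W_\ell$ is the local root number of $\Pi$ \cite[Theorem 4.4]{GI}. Let $\mathbf V_\ell$ be the sum of $\mathbf V'_\ell$ and a hyperbolic plane; it has the same sign as $\mathbf V'_\ell$.

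The spaces $\mathbf V_\ell$ come from a global definite space $\mathbf V$. For odd $n$, this holds because the two definite real spaces have opposite signs. For even $n$, a definite real space of dimension $2j$ has sign $(-1)^j$, and \eqref{sgn} shows that the product of the signs of the $\mathbf V_\ell$ is $-(-1)^{n/2}=(-1)^{m/2}$. Put $G=\mathrm U(\mathbf V)$.

All the local lifts of $\pi$ to $G$ are non-zero. At a non-split prime, the lift is the Langlands quotient of $\mu_\ell|\cdot|^{1/2}\rtimes\pi'_\ell$ \cite[Theorem 4.3]{AG}. At a split place, it is induced from $\pi_w\otimes(\mu_w\circ\det)$ \cite{Min}. At infinity both groups are compact. By \cite{KV}, for one choice of $\chi_0^{\pm1}$ and all large $e$, the lift of $\pi_\infty$ is non-zero and has the expected infinitesimal character.

The Rallis inner product formula (\cite[Theorem 1.3]{GQT}, \cite{Ich}) expresses the inner product of two global lifts as a non-zero multiple of $L(3/2,\Pi\otimes\chi^{-1})$ times finitely many normalized local zeta integrals. The $L$-value is an absolutely convergent Euler product, so it is non-zero. Each local integral is non-zero for suitable data because the local lift is non-zero. At finite places this is \cite[Proposition 11.6]{GQT}, and at infinity it is Schur orthogonality. So the global lift of $\pi$ is non-zero. Its twist by $\chi$ is the required $\sigma$.
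\end{proof}

Enlarge $S$ so that $\sigma$ is spherical outside $S$, for all $e$, with respect to fixed hyperspecial subgroups. For each $\ell\in S$, fix a place $w(\ell)$ above it.

From now on, $p$ is as in Theorem~\ref{thmA}, and $e=p-1$. The $p$-adic avatar of $\chi$ then takes values in $1+p\Z_p$. Let $\fp$ be the prime above $p$ at which $\chi$ has positive Hodge--Tate weight. We take $p$ so large that the following hold.
\begin{itemize}
\item $p>2m$, and $p$ divides neither $h_K$, nor the order of a finite subgroup of $G(\Q)$, nor $\mathrm N(w)^2-1$ for $w$ above $S$.
\item The Hodge--Tate weights of $V\oplus1\oplus\varepsilon$ lie in an interval of length less than $p-2$. At $\fp$, those of $V$ are smaller than those of $\chi\oplus\chi\varepsilon$.
\item The vanishing in (loc) holds at every $w$ above $S$. If $\Pi_w$ is unramified, this is true for large $p$ because the Frobenius eigenvalues concerned are fixed algebraic numbers different from $1$.
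\end{itemize}
Let $\FF\supset\FF_{p^2}$ be a finite field containing all the eigenvalues that occur below, and put $\cO=W(\FF)$. We regard $\Vb$ as an $\FF$-vector space.

\subsection{A cuspidal type at $p$}
Let $\theta(x)=[x]^{p-1}$, a character of $\FF_{p^2}^\times$ of order $p+1$. Let $\Theta$ be an $\cO$-lattice in the associated cuspidal representation of $\GL_2(\FF_p)$. It has rank $p-1$, and the constituents of $\Theta/p$ are $1$ and $\Sym^{p-3}\otimes\det$.

We say that a two-dimensional representation of $G_{\Q_p}$ is \emph{of type $\theta$} if it is potentially crystalline with Hodge--Tate weights $\{0,-1\}$ and inertial type $\theta\oplus\theta^{-1}$. Such a representation is absolutely irreducible, since $\theta^p\neq\theta$.

\begin{prop}\label{prop:local}
Let $\TT$ be a reduced finite flat local $\cO$-algebra with residue field $\FF$. Let $\varrho:G_{\Q_p}\to\GL_2(\TT[1/p])$ have all its specializations of type $\theta$, and suppose that its trace is $\TT$-valued and lifts $\omega+1$. Then, in a suitable basis,
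\[
\TT[\varrho(G_{\Q_p})]=\begin{pmatrix}\TT&p\TT\\ \TT&\TT\end{pmatrix}.
\]
Modulo $p$, the entries $\varrho_{11}$ and $\varrho_{22}$ are unramified twists of $\omega$ and $1$. The class in $H^1(\Q_p,\FF(1))$ defined by $p^{-1}\varrho_{12}$ is peu ramifi\'ee.
\end{prop}
\begin{proof}
After an unramified twist, $\det\varrho=\varepsilon$. Diagonalize an element $g_0$ with $\omega(g_0)\neq1$, putting first the eigenvalue that lifts $\omega(g_0)$. As $H^1(\Q_p,\omega^{-1})$ is one-dimensional, the lower left entries generate a cyclic $\TT$-module \cite[Theorem 1.5.5]{BC}. This module is faithful by irreducibility. After rescaling, $\varrho$ is thus a $\TT$-valued lift of the non-split representation $\bar\varrho=\left(\begin{smallmatrix}\omega&0\\ *&1\end{smallmatrix}\right)$.

Let $R$ be the deformation ring of $\bar\varrho$ over $\Z_p$ of type $\theta$ and determinant $\varepsilon$. We use two results of Savitt \cite[Theorem 6.23]{Sav}: this ring is $\Z_p[[X]]$, and a tr\`es ramifi\'ee extension of $1$ by $\omega$ has no lift of type $\theta$. (Formal smoothness can be checked after extending coefficients.) With $g_0$ diagonal, the universal representation generates the algebra $\left(\begin{smallmatrix}R&J\\ R&R\end{smallmatrix}\right)$ for some ideal $J$.

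The only Serre weight of $\bar\varrho$ is $\Sym^{p-3}\otimes\det$. By the geometric Breuil--M\'ezard theorem \cite[\S1.1]{EG}, the reduced scheme $\operatorname{Spec}R/p$ lies in the crystalline deformation space of weights $\{-1,1-p\}$. By Fontaine--Laffaille theory, all these crystalline lifts are ordinary. Hence $J\subset pR$, and the diagonal entries modulo $p$ are as stated.

Suppose that $J\neq pR$. At a $\Z_p$-point of $R$, the upper right entries are then divisible by $p^2$, so some stable lattice has reduction $\omega\oplus1$. Let $F$ be the completion of $\Q_p^{\mathrm{ur}}(p^{1/(p+1)})$. Over $F$ the lattice is crystalline, so it comes from a $p$-divisible group \cite{Kis}. This group has slope $1/2$ because the Weil--Deligne representation is irreducible. It is thus a one-dimensional formal group of height two.

Its $p$-torsion points are defined over $F(\mu_p)$, whose value group is $\frac{2}{p^2-1}\Z$. Consider the Newton polygon of $[p](X)/X$. If it has a single slope, the points have valuation $1/(p^2-1)$. Otherwise it has a vertex $(p-1,j/(p+1))$ with $0<j<p$, and some point has valuation $j/(p(p^2-1))$. Neither number lies in the value group. Therefore $J=pR$.

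Finally, the class of $p^{-1}\varrho_{12}$ is the reduction of a lattice at any $\Z_p$-point of $R$. It is peu ramifi\'ee by Savitt's second result.
\end{proof}

\subsection{Hecke modules}
\begin{de}
A \emph{Taylor--Wiles datum of level $N\ge1$} is a finite set $Q$ of primes $\fq$ of $K$, lying above distinct split primes outside $S\cup\{p\}$, with the following properties. We have $\mathrm N(\fq)\equiv1\bmod p^N$, the eigenvalues of $\Frob_\fq$ on $\Vb$ are distinct and different from $1$, and one eigenvalue $\alpha_\fq$ has been chosen. Let $\Delta_\fq$ be the quotient of order $p^N$ of $(\cO_K/\fq)^\times$, and put $\Delta_Q=\prod\Delta_\fq$. Let $\Sigma$ be the set of places above $S\cup\{p\}$, and put $\Sigma_Q=\Sigma\cup Q\cup cQ$.
\end{de}

\begin{prop}\label{prop:hecke}
There is an integer $D\ll_{K,\Pi,S}p^{4n+1}$ with the following property. For each Taylor--Wiles datum $Q$, there is a non-zero free $\cO[\Delta_Q]$-module $\cM_Q$ of rank at most $D$, and a reduced local $\cO[\Delta_Q]$-algebra $\TT_Q\subset\End_{\cO[\Delta_Q]}(\cM_Q)$. The algebra $\TT_Q$ is generated over $\cO$ by the values of a pseudo-character of $G_{K,\Sigma_Q}$ lifting $\omega\oplus\Vb\oplus1$. The semisimple representation $\rho$ attached to any homomorphism $\TT_Q\to\Qpb$ satisfies:
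\begin{enumerate}
\item[(a)] $\rho^c\cong\rho^\vee(1)$;
\item[(b)] $\rho|_{G_\fp}$ has a crystalline subrepresentation $\rho'$ with the same Hodge--Tate weights and residual constituents as $V|_{G_\fp}$, and $(\rho/\rho')\otimes\chi^{-1}$ is of type $\theta$;
\item[(c)] for $\ell\in S$, the group $G_{w(\ell)}$ stabilizes a line and acts on it by a character lifting $1$;
\item[(d)] for $\fq\in Q$, $\rho|_{G_\fq}$ is the sum of an unramified representation and a character $\delta$ with $\delta(\Frob_\fq)\equiv\alpha_\fq$, and $\delta$ is given on inertia by the action of $\Delta_\fq$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the following fact repeatedly \cite[\S4]{Cas}. Let $U$ be a compact open subgroup with an Iwahori factorization relative to a parabolic subgroup with Levi $L$. The part of the $U$-invariants of an admissible representation on which the operators attached to positive central elements of $L$ are invertible is the space of $(U\cap L)$-invariants of the Jacquet module.

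\emph{Construction.} For $\ell\in S$, put $w=w(\ell)$. Let $P_\ell$ be a parabolic subgroup with Levi $K_w^\times\times\GL_{m-1}$ if $\ell$ splits, and $K_w^\times\times\mathrm U(n)$ otherwise. By Proposition~\ref{prop:theta}, the character $\mu_w\chi_w|\cdot|^{-1/2}$ of $K_w^\times$ occurs in the normalized Jacquet module of $\sigma_\ell$. Choose $U_\ell$ with an Iwahori factorization, normalized by $\cO_{K_w}^\times$, and small enough to detect this character. We use the commuting operators $[U_\ell xU_\ell]$ for $0\neq x\in\cO_{K_w}$. As $\chi$ is unramified, the resulting tame level $U^p$ can be chosen independently of $p$.

Identify $G(\Q_p)$ with $\GL_m(\Q_p)$ using $\fp$, and let $U_p$ be the parahoric subgroup of type $(n,2)$. Let $\xi$ be a stable $\cO$-lattice in the algebraic representation determined by $\sigma_\infty$. For an $\cO[\GL_2(\FF_p)]$-module $Y$, let $\cM(Y)$ be the space of algebraic modular forms on $G$ of level $U^pU_p$ with values in $\xi\otimes Y$. This functor is exact, as the arithmetic stabilizers have order prime to $p$. Both $[\GL_m(\Z_p):U_p]$ and, by Weyl's formula, the rank of $\xi$ are $O(p^{2n})$. So $D=\operatorname{rank}\cM(\Theta)$ is $O(p^{4n+1})$.

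For $1\le i\le n$, let $U_{p,i}$ be the operator attached to $\mathrm{diag}(p1_i,1_{m-i})$, with the usual integral normalization by the lowest weight of $\xi$. These operators commute and are functorial in $Y$. Let $k_1<\dots<k_n$ be the Hodge--Tate weights of $V$ at $\fp$. On a constituent $\pi'\otimes\pi''$ of a Jacquet module, with $\pi'$ unramified, $U_{p,i}$ acts, up to a fixed unit, by $p^{-k_1-\dots-k_i}$ times the $i$-th elementary symmetric function of the crystalline Frobenius eigenvalues belonging to $\pi'$.

Localize at the maximal ideal given by the eigenvalues of $\sigma$. We use the spherical operators at split primes, the operators above at $S$, and the $U_{p,i}$ with $\pi'=\Pi_\fp\otimes\mu_\fp$. The eigenvalue of $U_{p,n}$ is a unit. The localization of $\cM(\cO)$ is non-zero, and $\FF$ is a constituent of $\Theta/p$. By exactness, the localization $\cM_\emptyset$ of $\cM(\Theta)$ is non-zero.

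To define $\cM_Q$, replace the level at $\fq\in Q$ by the kernel of the map from the parahoric subgroup of type $(1,m-1)$ to $\Delta_\fq$. Then localize also at the eigenvalue corresponding to $\alpha_\fq$. The module $\cM_Q$ is free over $\cO[\Delta_Q]$, again because the stabilizers have order prime to $p$. Let $\TT_Q$ be generated by the spherical operators at split primes.

\emph{Galois representations.} Let $\sigma'$ contribute to $\cM_Q$. By \cite[Theorem 2.1 and \S7]{CZ}, it has an Arthur parameter, which determines $\sigma'$ at split places. We twist this parameter by $\mu^{-1}|\cdot|^{1/2}$ and take the associated Galois representation $\rho$. This gives the pseudo-character and (a).

At $\fq\in Q$, the cuspidal support of $\sigma'_\fq$ consists of a tame character corresponding to $\alpha_\fq$ and $m-1$ unramified characters. The first is linked to none of the others, since $\alpha_\fq$ is a simple residual eigenvalue and $\mathrm N(\fq)\equiv1$. So $\sigma'_\fq$ is irreducibly induced from that character and an unramified representation. This proves (d), and taking traces of inertia shows that $\Delta_Q$ acts through $\TT_Q$. If $\Delta_\fq$ acts trivially, then $\sigma'_\fq$ is unramified and contributes one dimension. Thus the rank of $\cM_Q$ over $\cO[\Delta_Q]$ is that of $\cM_\emptyset$ over $\cO$.

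At $\fp$, the representation $\sigma'_\fp$ is induced from $\pi'\otimes\pi''$, where $\pi'$ is unramified and $\pi''$ is supercuspidal and contains $\Theta$. Since $U_{p,n}$ acts by a unit, the Newton number of the summand of $D_{\mathrm{pst}}(\rho)$ given by $\pi'$ is the sum of the $n$ smallest Hodge--Tate weights. This summand is therefore weakly admissible. It defines a crystalline subrepresentation $\rho'$ with the weights of $V$, and the quotient $\rho''$ is of type $\theta$ after twisting by $\chi^{-1}$.

It remains to identify the residual constituents in (b). The eigenvalue of $U_{p,n}$ gives $\det\bar\rho'=\det\Vb$, so $\det\bar\rho''=\omega$. By (dist), either $\bar\rho''$ has constituents $1,\omega$, as we want, or both characters occur in $\bar\rho'$. In the second case, Fontaine--Laffaille theory shows that $0$ and $-1$ are weights of $V$. If $V$ is ordinary, all the $U_{p,i}$ act by units, so $\rho'$ is ordinary with the same residual characters as $V$. If not, then $n=2$ and $U_{p,1}$ acts by a non-unit, so $\bar\rho'$ is irreducible. Both conclusions are contradictions, which proves (b).

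As $\rho''$ is irreducible, (b) shows that $\rho$ has no one-dimensional constituent. A non-generic parameter would give two constituents differing by a Tate twist, and these would be characters because $\Vb$ is irreducible. So the parameter is generic. By \cite[Theorem 2.6]{CZ}, every $\sigma'_\ell$ is then tempered, with the parameter given by $\rho$. In particular $\rho$ is unramified outside $\Sigma_Q$.

Finally, let $\ell\in S$. The normalized Jacquet module of $\sigma'_\ell$ along $P_\ell$ contains a character $\nu\equiv\mu_w\chi_w|\cdot|^{-1/2}$ of $K_w^\times$. Write $\nu=\nu_0|\cdot|^x$ with $\nu_0$ unitary. Since $\sigma'_\ell$ is tempered, its parameter contains $\nu_0\boxtimes S_{2x+1}$, where $S_j$ is the $j$-dimensional representation of $\SL_2$. For discrete series of general linear groups this is standard, and for those of unitary groups it is \cite[Lemma 3.6]{MT} with \cite{Moe}. The tempered case follows from the geometric lemma. Hence $\nu$ occurs in the kernel of the monodromy operator. After the twist by $\mu^{-1}|\cdot|^{1/2}$, this gives a stable line with character congruent to $\chi\equiv1$. This proves (c).
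\end{proof}

\section{Triple products at Taylor--Wiles primes}\label{sec:triple}

We now choose the Taylor--Wiles primes. Besides killing the adjoint dual Selmer group, they will make certain cup products as independent as possible.

\subsection{The groundwork}
Put $\Vb^*=\Vb^\vee(1)$ and $\fg=\End(\Vb)$. As \eqref{eq:pairing} is symmetric, the $G_\Q$-module $W=\mathrm{Ind}_K^\Q\Vb=\Vb\oplus\Vb^*$ carries an equivariant alternating form $(\ ,\ )$ with values in $\FF(1)$, for which both summands are isotropic. The embedding $\fg\subset\mathfrak{sp}(W)$ makes $\fg$ a $G_\Q$-module. Here $c$ acts by $-1$ on scalars, and $\dim\fg^{c=1}=n(n-1)/2$. The map
\begin{equation}\label{eq:moment}
\fg\times W\times W\to\FF(1),\qquad (X,u,u')\mapsto(Xu,u')
\end{equation}
is $G_\Q$-equivariant and symmetric in $u,u'$.

For $\Xi\subset\Sigma_Q$, let $H^i_\Xi$ denote the cohomology of $G_{K,\Sigma_Q}$ with compact support at $\Xi$, defined by the shifted cone of restriction to the $G_w$ with $w\in\Xi$. There are graded-commutative cup products $H^i_\Xi\times H^j_{\Xi'}\to H^{i+j}_{\Xi\cup\Xi'}$ for disjoint $\Xi,\Xi'$, and there is a $c$-invariant trace $H^3_{\Sigma_Q}(\FF(1))\cong\FF$; see \cite[Chapters 5--6]{Nek}. Put
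\[
H=H^1_{\{\bar\fp\}}(\Vb),\qquad H'=H^1_{\{\bar\fp\}}(\Vb(-1)),\qquad H''=H^1_{\Sigma_Q-\{\bar\fp\}}(\Vb^*(1)).
\]
By (loc) and (dist), these are the groups of global classes that vanish at the indicated places. They do not depend on $Q$, because the local cohomology of these modules vanishes at $Q\cup cQ$. The local cohomology of $\Vb$ also vanishes above $S$, so $cH=H^1_{\Sigma_Q-\{\bar\fp\}}(\Vb^*)$.

Put $r=\dim H$ and $s=\dim H'$. As $H^1(K_{\bar\fp},\Vb)$ has dimension $n$,
\begin{equation}\label{eq:r}
\dim H^1(G_{K,\Sigma},\Vb)\le r+n .
\end{equation}
In the Greenberg--Wiles formula for $H'$, the place $\fp$ contributes $n$, the infinite place contributes $-n$, and the other terms vanish by (loc) and (dist). Hence $\dim H''=s$.

Define a $c$-stable Selmer structure $\cL_Q$ on $\fg$ over $K$ as follows. There is no condition above $S$. At $\fp$ we take the Fontaine--Laffaille classes. At $\fq\in Q$ we take the classes whose restriction to inertia is a multiple of the projector $e_{\alpha_\fq}$ onto the $\alpha_\fq$-eigenline. The conditions at $\bar\fp$ and $\bar\fq$ are the conjugates of these. Put
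\[
\ft_Q=H^1_{\cL_Q}(K,\fg)^{c=1}.
\]

For $h\in\ft_Q$ and $(x,y)$ in $H\times cH$ or $H'\times H''$, let $[h,x,y]\in\FF$ be the trace of $h\cup x\cup y$. Invariance under $c$, the symmetry of \eqref{eq:moment} and graded commutativity give
\begin{equation}\label{eq:alt}
[h,x,cx']=-[h,x',cx]\qquad(x,x'\in H).
\end{equation}
We obtain linear maps, compatible with enlarging $Q$,
\begin{equation}\label{eq:Lambda}
\Lambda:=\textstyle\bigwedge^2H\oplus(H'\otimes H'')\longrightarrow\ft_Q^\vee .
\end{equation}

\begin{thm}\label{thm:generic}
For every $N$, there is a Taylor--Wiles datum $Q$ of level $N$ such that $\dim\ft_Q=\#Q$ and \eqref{eq:Lambda} is injective. Its cardinality can be bounded independently of $N$.
\end{thm}

\subsection{Killing the dual Selmer group}
Let $L$ be the extension of $K(\mu_{p^N})$ cut out by $\Vb$. It is Galois over $\Q$. Since $p>2m$ and $\Gamma$ is absolutely irreducible, $H^1(\Gamma,\Vb)=0$ by \cite[Theorem A]{Gur}, and $H^1(\Gamma,\FF)=H^1(\Gamma,\fg)=0$ by \cite[Theorem 9]{GHTT}. In particular $\Gal(L/K(\mu_{p^N}))=\Gamma$. By inflation and restriction, classes with coefficients in $\Vb(j)$, $\Vb^*(j)$ or $\fg(1)$ are determined by their restrictions to $G_L$.

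\begin{lem}\label{lem:Q0}
There is a datum $Q_0$ of level $N$, of cardinality bounded independently of $N$, with $H^1_{\cL_{Q_0}^\perp}(K,\fg(1))=0$. For every $Q\supset Q_0$, we have $\dim\ft_Q=\#Q$.
\end{lem}
\begin{proof}
The dual condition at $\fq\in Q$ consists of the unramified classes $\zeta$ with $\tr(e_{\alpha_\fq}\zeta(\Frob_\fq))=0$. Let $\zeta$ be a non-zero class in the dual Selmer group. The span of $\zeta(G_L)$ is a non-zero $\Gamma$-submodule of $\fg$. By (Im), there is $\gamma\in G_{K(\mu_{p^N})}$, with distinct eigenvalues different from $1$, and an eigenvalue $\alpha$, such that $\tr(e_\alpha\,\cdot)$ is non-zero on this span. So $\tr(e_\alpha\zeta(g\gamma))\neq0$ for some $g\in G_L$. By Chebotarev's theorem, adding one prime removes $\zeta$. Induction gives $Q_0$.

For the second claim, apply the Greenberg--Wiles formula to $\fg$ over $\Q$. The global $H^0$-terms vanish. The prime $p$ contributes $n(n-1)/2$ by \cite[Corollary 2.4.3]{CHT}, and infinity contributes $-n(n-1)/2$. The primes in $S$ contribute $0$ by (loc), and each prime in $Q$ contributes $1$.
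\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}
Let $0\neq\lambda\in\Lambda$. It suffices to find $\fq$ such that $\lambda$ is non-zero on $\ft_{Q_0\cup\{\fq\}}$, since we can then add at most $\dim\Lambda$ such primes. Suppose that there is no such $\fq$.

Write $\lambda$ as a sum of terms $x\wedge x'$ and $x\otimes y$. Let $\kappa_0\in H^2_{\Sigma}(\fg(1))$ be the corresponding sum of the classes $x\cup cx'$ and $x\cup y$, and put $\kappa=\kappa_0+c\kappa_0$. Since $c(x\cup y)=-cy\cup cx$, we have $\kappa=\sum_ix_i\cup y_i$, where
\begin{equation}\label{eq:tensor}
0\neq\sum_ix_i\otimes y_i\in\bigoplus_{j=-1}^{1}H^1(K,\Vb(j))\otimes H^1(K,\Vb^*(-j)).
\end{equation}
The class $\kappa$ is $c$-invariant, so it annihilates the $(-1)$-eigenspace of $c$ in $H^1_{\cL_Q}(K,\fg)$. By assumption it also annihilates $\ft_Q$. So it annihilates all of $H^1_{\cL_Q}(K,\fg)$, both for $Q=Q_0$ and for every $Q=Q_0\cup\{\fq\}$.

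Apply Poitou--Tate duality with $Q=Q_0$. It shows that $\kappa$ is the boundary of a collection of local classes $\zeta_w\in\cL_w^\perp$, for $w\in\Sigma_{Q_0}$. Fix cocycles $x_i,y_i$, and local primitives of $\sum x_i\cup y_i$ that define $\kappa$. There is then a cochain $\zeta$ on $G_{K,\Sigma_{Q_0}}$ with $d\zeta=\sum x_i\cup y_i$, which differs from these primitives by the $\zeta_w$.

Choose $\gamma_0\in G_{K(\mu_{p^N})}$ with distinct eigenvalues different from $1$. As $n\ge2$, it has an eigenvalue $\alpha\neq\pm1$. We trivialize Tate twists over $K(\mu_p)$. Write $x_{i,\alpha}$ and $y_{i,\alpha}$ for the coordinates of $x_i$ and $y_i$ along an $\alpha$-eigenvector and the dual eigenvector.

Let $\fq$ be a Taylor--Wiles prime with Frobenius $\gamma\in G_L\gamma_0$, and take $\alpha_\fq=\alpha$. On $G_\fq$ we have $x_i=du_i$, where $u_i=(\gamma-1)^{-1}x_i(\gamma)$. At level $Q=Q_0\cup\{\fq\}$, the class $\kappa$ is therefore the boundary of the same $\zeta_w$ together with unramified classes at $\fq$ and $\bar\fq$. The one at $\fq$ is $\zeta_\fq=\zeta-\sum u_i\cup y_i$.

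Since the dual Selmer group for $Q_0$ vanishes, there is $h\in H^1_{\cL_Q}(K,\fg)$ that is ramified at $\fq$ and unramified at $\bar\fq$. In the pairing of $h$ with $\kappa$, only the term at $\fq$ can be non-zero. This term is a non-zero multiple of
\[
F(\gamma):=\tr(e_\alpha\zeta_\fq(\gamma))=\tr(e_\alpha\zeta(\gamma))-(\alpha-1)^{-1}\sum_ix_{i,\alpha}(\gamma)y_{i,\alpha}(\gamma).
\]
By Chebotarev's theorem, $F$ vanishes on all of $G_L\gamma_0$.

For $g,g'\in G_L$, put $\Phi(g,g')=\sum_ix_{i,\alpha}(g)y_{i,\alpha}(g')$. The equation for $d\zeta$ gives
\[
F(gg'\gamma_0)-F(g\gamma_0)-F(g'\gamma_0)+F(\gamma_0)=-\Phi(g,g')-\frac{\Phi(g,g')+\Phi(g',g)}{\alpha-1}.
\]
Thus $\Phi(g',g)=-\alpha\Phi(g,g')$. As $\alpha^2\neq1$, we conclude that $\Phi=0$.

On the other hand, $\Vb(-1)$, $\Vb$ and $\Vb(1)$ are irreducible and pairwise non-isomorphic. The values on $G_L$ of a non-zero class in $\bigoplus_jH^1(K,\Vb(j))$ therefore span a non-empty sum of these modules. So $x\mapsto x_\alpha|_{G_L}$ is injective on this direct sum, and the same holds for $y\mapsto y_\alpha|_{G_L}$. By \eqref{eq:tensor}, $\Phi\neq0$. This contradiction proves the theorem. \qed

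\section{Generators and relations for the Hecke algebra}\label{sec:gma}

Fix $Q$ as in Theorem~\ref{thm:generic}. Write $q=\#Q$ and $\TT=\TT_Q$, and let $\fm$ be the maximal ideal of $\TT$. Choose bases $(h_u)$, $(x_j)$, $(x'_l)$ and $(y_i)$ of $\ft_Q$, $H$, $H'$ and $H''$. Define matrices of linear forms in variables $A_1,\dots,A_q$ by
\[
\mathbf M_{ij}=\sum_u[h_u,x_j,cx_i]A_u,\qquad \mathbf M'_{il}=\sum_u[h_u,x'_l,y_i]A_u .
\]
By \eqref{eq:alt} and Theorem~\ref{thm:generic}, they satisfy
\begin{equation}\tag{gen.}\label{gen}
\begin{gathered}
\text{$\mathbf M$ is alternating of size $r$, and $\mathbf M'$ is square of size $s$;}\\
\text{the forms $\mathbf M_{ij}$ ($i<j$) and $\mathbf M'_{il}$ are linearly independent.}
\end{gathered}
\end{equation}
We lift their coefficients to $\cO$ arbitrarily. This section proves the following.

\begin{thm}\label{thm:relations}
There are $a_1,\dots,a_q\in\fm$ and $b_1,\dots,b_r,b'_1,\dots,b'_s,z\in\TT[1/p]$ with the following properties. Put $B=\sum\TT b_j$, $B'=\sum\TT b'_l+zB$ and $I=BB'$. Then $I$ is an ideal of $\TT$, we have $p\in I$ and $\fm=(a_1,\dots,a_q)+I$, and for all $i$,
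\[
\sum_j\mathbf M_{ij}(a)b_j\in(I+\fm^2)B,\qquad\sum_l\mathbf M'_{il}(a)b'_l\in(I+\fm^2)B'+zB .
\]
\end{thm}

\subsection{The matrix algebra}
The residual constituents $\omega,\Vb,1$ are distinct; we number them $1,2,3$. By \cite[Theorem 1.4.4]{BC}, the pseudo-character is the trace of a semisimple representation $\rho:G_K\to\GL_m(\TT[1/p])$ with
\[
\cR:=\TT[\rho(G_K)]=\begin{pmatrix}\TT&A_{12}^n&A_{13}\\A_{21}^n&M_n(\TT)&A_{23}^n\\A_{31}&A_{32}^n&\TT\end{pmatrix}.
\]
The $A_{ij}\subset\TT[1/p]$ are finitely generated $\TT$-modules with $A_{ij}A_{jk}\subset A_{ik}$. The ideal $I=\sum_{i\neq j}A_{ij}A_{ji}$ lies in $\fm$; we will see that it equals $BB'$. The diagonal blocks define representations $\rho_1,\rho_2,\rho_3$ over $\TT/I$.

Let $\{i,j,k\}=\{1,2,3\}$. A $\TT$-linear map $A_{ij}/A_{ik}A_{kj}\to\FF$ defines an $\cR$-module which is an extension of the $j$-th constituent by the $i$-th. It splits over $G_K$ only if the map is zero \cite[Theorem 1.5.5]{BC}.

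By Proposition~\ref{prop:hecke}(a), the rule $g^\dagger=\varepsilon(g)cg^{-1}c$ defines an anti-involution of $\cR$. We can choose the block idempotents with $e_1^\dagger=e_3$ and $e_2^\dagger=e_2$ \cite[Lemma 1.8.2]{BC}. Any triple of orthogonal idempotents lifting the same residual idempotents is conjugate to $(e_i)$ in $\cR$. Write $\cR_w=\TT[\rho(G_w)]$.

\begin{lem}\label{lem:atp}
The following hold.
\begin{enumerate}
\item[(i)] $p\in A_{13}A_{31}$.
\item[(ii)] At $\fp$, the characters $\rho_1\omega^{-1}$ and $\rho_3$ are unramified, and $\rho_2$ is Fontaine--Laffaille.
\item[(iii)] An $\cR\otimes\FF$-module which is an extension of $1$ by $\omega$ is peu ramifi\'e at $\fp$.
\item[(iv)] There is a triple $(e''_i)$ in $\cR_{\bar\fp}$, conjugate to $(e_i)$, with $e''_2\cR_{\bar\fp}(e''_1+e''_3)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
By (dist), the restrictions of $\omega,\Vb,1$ to $G_\fp$ have no constituent in common. So the residual idempotents lift to a triple $(e'_i)$ in $\cR_\fp$. Put $e'=e'_1+e'_3$. At each point of $\TT$, the idempotent $e'_2$ has rank $n$ on $\rho'$ and is zero on $\rho/\rho'$. Its image is therefore $\rho'$, and $e'\cR_\fp e'_2=0$. Applying $\dagger$ gives (iv).

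The middle block is now a representation $G_\fp\to\GL_n(\TT)$, which is a lattice in a crystalline representation with the weights of $V$. Hence $\rho_2$ is Fontaine--Laffaille. The quotient $e'\cR_\fp e'$ of $\cR_\fp$ is the algebra of Proposition~\ref{prop:local} for $(\rho/\rho')\otimes\chi^{-1}$. As $\chi\equiv1\bmod p$, that proposition gives (i) and the rest of (ii). The idempotent $e'_2$ kills any module as in (iii), so $\cR_\fp$ acts on it through this quotient. This gives (iii).
\end{proof}

At $\fq\in Q$, Proposition~\ref{prop:hecke}(d) shows that inertia acts by
\begin{equation}\label{eq:inertia}
\rho(g)=1+(\delta(g)-1)\tilde e_{\alpha_\fq},
\end{equation}
where $\tilde e_{\alpha_\fq}\in\cR_\fq$ is the idempotent lifting $e_{\alpha_\fq}$ that is a polynomial in Frobenius. Applying $\dagger$ gives a similar formula at $\bar\fq$. So a finite $\cR$-module whose constituents are all $1$ or $\omega$ is unramified at $Q\cup cQ$.

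\begin{lem}\label{lem:units}
We have $A_{13}=A_{12}A_{23}$.
\end{lem}
\begin{proof}
By Nakayama's lemma, it suffices to show that every $\cR\otimes\FF$-module $\cE$ which is an extension of $1$ by $\omega$ splits.

We first show that $\cE$ splits at $w=w(\ell)$, for $\ell\in S$. At each point of $\TT$, choose a line as in Proposition~\ref{prop:hecke}(c). Together these give a character $\eta\equiv1$ of $G_w$, whose values generate a finite local extension $\TT'$ of $\TT$. Put $\cR'=\TT'\cR$ and $e=e_1+e_2$. The module $\omega\oplus\Vb$ has no $G_w$-invariants. So there are finitely many $x_g\in e\cR'e$, indexed by $g\in G_w$, such that
\[
x=\sum_gx_g(\rho(g)-\eta(g))
\]
satisfies $xe\equiv e$ modulo the radical. After multiplying on the left by a unit of $e\cR'e$, we have $xe=e$.

Since $x$ kills the chosen lines, they form the image of the idempotent $y=e_3-xe_3$. Thus $\rho(g)y=\eta(g)y$ for $g\in G_w$. The lower right entry of this equation gives $\eta(g)\in\TT+I\TT'$. By Nakayama's lemma $\TT'=\TT$, so $y\in\cR$. Then $y\cE$ is a $G_w$-stable complement to $\omega$ in $\cE$.

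The dual of $\cE$, with $\cR$ acting through $\dagger$, is $(\cE^c)^\vee(1)\cong\cE^c$. So the argument above and Lemma~\ref{lem:atp}(iii) also apply to $\cE^c$. Together with \eqref{eq:inertia}, this shows that the class of $\cE$ in $H^1(K,\FF(1))=K^\times\otimes\FF$ has valuation zero at every finite place. As $p\nmid h_K\#\cO_K^\times$, the class is zero.
\end{proof}

\begin{lem}\label{lem:polar}
After rescaling the last basis vector, $A_{12}=A_{23}=:B$ and $A_{21}=A_{32}=:B'$. There is an element $z$ with $A_{31}=\TT z+B'^2$. Moreover $I=BB'$.
\end{lem}
\begin{proof}
By the last two lemmas, $p\in A_{12}A_{23}A_{31}$. Hence $\cR[1/p]=M_m(\TT[1/p])$. By the Skolem--Noether theorem, $x^\dagger=J^{-1}\,{}^tx\,J$, where $J$ is block anti-diagonal and ${}^tJ=\pm J$ at each point of $\TT$. Since $\dagger$ preserves $M_n(\TT)$, we can scale $J$ so that its middle block lies in $\GL_n(\TT)$. This block reduces to the symmetric pairing \eqref{eq:pairing} on $\Vb$. The sign is therefore an element of $\TT$ of square $1$ that is congruent to $1$, so $J$ is symmetric.

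Rescale the last basis vector so that both corner entries of $J$ are $1$. Then $A_{12}=A_{23}$ and $A_{21}=A_{32}$. Furthermore, $\dagger$ fixes the $(3,1)$-entry and exchanges the $(1,1)$- and $(3,3)$-entries.

Let $\phi=\left(\begin{smallmatrix}\omega&0\\ *&1\end{smallmatrix}\right)$ come from a map $A_{31}/B'^2\to\FF$. The description of $\dagger$ shows that $\phi(cgc)$ is the conjugate of $\phi(g)$ by $\mathrm{diag}(-1,1)$. So the class of $\phi$ comes from $H^1(\Q,\omega^{-1})$. It is unramified outside $p$, by \eqref{eq:inertia} and because $p\nmid\mathrm N(w)^2-1$ for $w$ above $S$. The $\omega^{-1}$-part of the $p$-class group of $\Q(\mu_p)$ vanishes by Herbrand's theorem, as the second Bernoulli number is $1/6$. Such classes therefore inject into the line $H^1(\Q_p,\omega^{-1})$, and $A_{31}/B'^2$ is cyclic.

Finally, $A_{13}A_{31}=B\cdot A_{23}A_{31}\subset BB'$, so $I=BB'$.
\end{proof}

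\subsection{Proof of Theorem \ref{thm:relations}}
We have $p\in I$ by Lemma~\ref{lem:atp}(i). Put $I'=I+\fm^2$ and $\overline\TT=\TT/I'$.

Over $\overline\TT$, the characters $\rho_1\omega^{-1}$ and $\rho_3$ have order dividing $p$. They are unramified everywhere, by Lemma~\ref{lem:atp}(ii), its transform under $\dagger$, formula \eqref{eq:inertia}, and the condition $p\nmid\mathrm N(w)-1$ above $S$. So they are trivial.

Hence $\overline\TT$ is generated by the traces of $\rho_2$. This is a first-order deformation of $\Vb$ with $\rho_2^c\cong\rho_2^\vee(1)$. It satisfies the conditions $\cL_Q$, by Lemma~\ref{lem:atp}(ii) and \eqref{eq:inertia}. So $\rho_2\cong(1+\sum_ua_uh_u)\Vb$ for some $a_u\in\fm$, and these elements generate $\fm/I'$. It follows that $\fm=(a_1,\dots,a_q)+I$.

Put $\mathbf B=B/I'B$. The left ideal $\cR e_3$ is the column $(A_{13},B^n,\TT)$. Since $A_{21}A_{13}=B'B^2\subset I'B$, the column $(A_{13},I'B^n,I')$ is a submodule. The quotient is an extension
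\[
0\to\rho_2\otimes_{\overline\TT}\mathbf B\to\cE\to\overline\TT\to0 .
\]
By Lemma~\ref{lem:atp}(iv), $e''_3\cE$ is a $G_{\bar\fp}$-stable complement. So the class of $\cE$ lies in $H^1_{\{\bar\fp\}}(\rho_2\otimes\mathbf B)$. Write its image in $H\otimes B/\fm B$ as $\sum_jx_j\otimes b_j$, with $b_j\in B$. Every non-zero functional on $B/\fm B$ gives a non-split extension, so the $b_j$ generate $B$.

Now consider the exact sequence
\[
0\to\Vb\otimes\fm\mathbf B\to\rho_2\otimes\mathbf B\to\Vb\otimes\mathbf B/\fm\mathbf B\to0 .
\]
Its connecting map on $H^1_{\{\bar\fp\}}$ sends $x\otimes b$ to $\pm\sum_u(h_u\cup x)\otimes a_ub$. It kills $\sum_jx_j\otimes b_j$, because that class lifts. Pairing with $cx_i$ gives $\sum_j\mathbf M_{ij}(a)b_j=0$ in $\mathbf B$. This is the first relation.

For the second, put $\mathbf B'=B'/(I'B'+zB)$. We have $A_{23}A_{31}=zB+BB'^2\subset zB+I'B'$. So $\cR e_1$ has a quotient that is an extension of $\overline\TT(1)$ by $\rho_2\otimes\mathbf B'$, and $e''_1$ splits it at $\bar\fp$. Its class reduces to an element $\sum_lx'_l\otimes b'_l$ of $H'\otimes\mathbf B'/\fm\mathbf B'$. As before, the $b'_l$ generate $\mathbf B'$, so $B'=\sum\TT b'_l+zB$. Apply the connecting map and pair with $y_i\in H''$. This gives the second relation. \qed

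\section{Bounding Selmer groups}\label{sec:bound}

To prove Theorem~\ref{thmA}, we compare an upper and a lower bound for the multiplicity of a patched Hecke algebra. For a graded $\FF$-algebra $R$ of dimension $d$, define $e(R)$ by
\[
\sum_{i<t}\dim R_i\sim e(R)\,t^d/d!\qquad(t\to\infty).
\]

\subsection{A multiplicity estimate}
Let $\mathbf M,\mathbf M'$ satisfy \eqref{gen}, and put
\[
\cA=\FF[A_1,\dots,A_q,X_1,\dots,X_r,X'_1,\dots,X'_s,Z]/(\mathbf MX,\ \mathbf M'X').
\]
Give the variables $A_u,X_j,X'_l,Z$ the degrees $1,1,1,2$ and the weights $0,1,-1,-2$. Let $\cA^0$ be the part of weight zero. It is generated by the $A_u$, the $X_jX'_l$ and the $ZX_iX_j$, which have degrees $1$, $2$ and $4$.

\begin{prop}\label{prop:mult}
Suppose that $r\ge3$. If $R$ is a graded quotient of $\cA^0$ of dimension $q+1$, then
\[
e(R)\ge\tfrac1{40}(5/4)^{\lfloor r/2\rfloor}.
\]
\end{prop}
\begin{proof}
Put $\beta=\binom r2$ and $\nu=\lfloor r/2\rfloor$. Let $Y$ be the variety of pairs $(M,x)$, where $M$ is an alternating $r\times r$ matrix, $x\neq0$ and $Mx=0$. It is a vector bundle over $\{x\neq0\}$, so it is geometrically integral of dimension $\beta+1$. Let $\cY\subset\FF(Y)$ be the algebra generated by the $M_{ij}$ in degree $1$ and the $x_i$ in degree $2$.

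\emph{Step 1: $e(\cY)\ge(5/4)^\nu/10$.} The functions $\kappa_{ij}=M_{ij}x_ix_j$ are antisymmetric and satisfy $\sum_j\kappa_{ij}=0$. Call a pair $\{i,j\}$ a \emph{chord} if $i-j\not\equiv\pm1\bmod r$. The $x_i$, the $\kappa_{ij}$ for the $\beta-r$ chords, and $\kappa=\kappa_{r1}$ are free generators of $\FF(Y)$. Each $\kappa_{i,i+1}$ is $\kappa$ plus a linear form in the chord variables.

Order Laurent monomials lexicographically with $\kappa$ first. The leading monomial of $m_l=M_{2l-1,2l}$ is then $\kappa/(x_{2l-1}x_{2l})$, for $1\le l\le\nu$. Consider the monomials in the $x_i$, the $m_l$ and the chord entries $M_{ij}$ that are divisible by no $m_lx_{2l-1}x_{2l}$ with $l\ge2$.

Such a monomial is determined by its leading monomial. Indeed, the exponents of the chord entries can be read off first. For $l\ge2$, we then know the exponents of $x_{2l-1}$ and $x_{2l}$ minus that of $m_l$, and the least of these three exponents is zero. The exponent of $\kappa$ gives that of $m_1$, and the remaining exponents follow. So these monomials are linearly independent. Their generating series by degree is
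\[
\frac{(1-t^5)^{\nu-1}}{(1-t)^{\beta-r+\nu}(1-t^2)^r}.
\]
It has a pole of order $\beta+1$ at $t=1$. Hence $e(\cY)\ge5^{\nu-1}/2^r\ge(5/4)^\nu/10$.

\emph{Step 2: $e(R)\ge e(\cY)/4$.} We may assume that $R$ is a domain. By \eqref{gen}, we may also assume that the $\mathbf M_{ij}$ with $i<j$ and the $\mathbf M'_{il}$ are among the variables $A_u$. Since $\cA^0$ is a direct summand of $\cA$, the map $\cA^0\to R$ extends to a map from $\cA$ to an algebraically closed field containing $R$. We denote the images of the variables by the same letters. As $\dim R>q$, we have $X\neq0$ and $(X',Z)\neq0$.

Suppose that $X'=0$, and put $x=Z^{1/2}X$. Then $(\mathbf M,x)$ is a point of $Y$, and $R$ lies in the field generated by this point and the other $q-\beta$ variables $A_u$. Since $\dim R=q+1$, the point is generic and these variables are independent over it. So $R$ is a polynomial ring, in $q-\beta$ variables of degree $1$, over the part of $\cY$ that is even in $x$. Multiplication by $x_1$ embeds the odd part in the even part. Hence $e(R)\ge e(\cY)/2$.

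Suppose instead that $X'_l\neq0$, and put $x=X'_lX$. Choose $j$ with $X_j\neq0$. The pair $(\mathbf M',[X'])$ is a point of the variety of square matrices with a line in their kernel, which is irreducible of dimension $s^2-1$. The fraction field of $R$ is generated by $(\mathbf M,x)$, by $(\mathbf M',[X'])$, by the remaining $q-\beta-s^2$ variables $A_u$, and by $ZX_j^2$. These have transcendence degree at most
\[
(\beta+1)+(s^2-1)+(q-\beta-s^2)+1=q+1,
\]
so they are generic and independent. In particular, the entries of $\mathbf M'$ other than $\mathbf M'_{11}$ are algebraically independent. Thus $R$ contains a polynomial ring over $\cY$ in $q-\beta-1$ variables of degree $1$ and one variable of degree $4$. Hence $e(R)\ge e(\cY)/4$.
\end{proof}

\subsection{Patching and the proof of Theorem \ref{thmA}}
We may assume that $r\ge3$. For each $N$, choose a datum $Q_N$ as in Theorem~\ref{thm:generic}. After passing to a subsequence, the number $q$, the matrices $\mathbf M,\mathbf M'$ and the rank $d\le D$ of $\cM_{Q_N}$ do not depend on $N$.

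Let $P$ be the power series ring over $\cO$ with one variable for each generator $A_u$, $X_jX'_l$, $ZX_iX_j$ of $\cA^0$, of the same degree. Let $\Fil^iP$ be the ideal generated by the monomials of degree at least $i$. We give every quotient of $P$ the induced filtration.

By Theorem~\ref{thm:relations}, sending the variables to $a_u$, $b_jb'_l$ and $zb_ib_j$ defines a surjection $P\to\TT_{Q_N}$. On $\TT_{Q_N}$ we have $\Fil^1=\fm$ and $p\in I\subset\Fil^2$. Let $v$ be a monomial in $a,b,b',z$ of degree $t$. If $v$ has weight $-1$, then $v(I+\fm^2)B\subset\Fil^{t+3}$. If $v$ has weight $1$, then $v((I+\fm^2)B'+zB)\subset\Fil^{t+3}$. The product of $v$ with the left side of the corresponding relation in Theorem~\ref{thm:relations} has degree $t+2$. It follows that $\operatorname{gr}\TT_{Q_N}$ is a graded quotient of $\cA^0$.

Let $S_\infty=\cO[[\Z_p^q]]$, with maximal ideal $\fn$. Choose generators of $\Delta_{Q_N}$ and a basis of $\cM_{Q_N}$. Since $S_\infty/\fn^N$ is a quotient of $\cO[\Delta_{Q_N}]$, we obtain maps
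\[
P\to\TT_{Q_N}\to M_d(S_\infty/\fn^N).
\]
The $d$-th power of each variable maps to a matrix with entries in $\fn$. By compactness, a subsequence of these maps converges uniformly to a continuous homomorphism $P\to M_d(S_\infty)$. Let $\TT_\infty$ be its image.

Each $\TT_{Q_N}$ contains $\cO[\Delta_{Q_N}]$ and $P$ is compact, so $\TT_\infty$ contains $S_\infty$. Each $\Fil^iP$ is also compact. So an element of $P$ that maps into $\Fil^i\TT_{Q_N}$ for all $N$ maps into $\Fil^i\TT_\infty$. Hence $p\in\Fil^2\TT_\infty$, and $\operatorname{gr}\TT_\infty$ is a graded quotient of $\cA^0$.

The ring $\TT_\infty$ is finite over $S_\infty$ and acts faithfully on $S_\infty^d$. Let $\TT'$ be its quotient by a minimal prime. This is a domain of dimension $q+1$, and its rank over $S_\infty$ is at most $d$. If $\fm'$ is its maximal ideal, then $\Fil^{4t}\TT'\subset\fm'^t\subset\Fil^t\TT'$. So $\operatorname{gr}\TT'$ has dimension $q+1$, and
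\[
\operatorname{length}(\TT'/\Fil^t)\le\operatorname{length}(\TT'/\fn^t\TT')\le(d+o(1))\frac{t^{q+1}}{(q+1)!}.
\]
Thus $e(\operatorname{gr}\TT')\le D$. Propositions~\ref{prop:mult} and~\ref{prop:hecke} now give
\[
(5/4)^{\lfloor r/2\rfloor}\le40D\ll p^{4n+1}.
\]
Since $2/\log(5/4)<9$, we have $r+n\le9(4n+1)\log p$ for large $p$. By \eqref{eq:r}, this is the stated bound. The last assertion of the theorem holds because $H^1(G_{K,\Sigma},T/\varpi T)$ surjects onto $H^1(G_{K,\Sigma},V/T)[\varpi]$. \qed

\subsection{Symmetric powers}
\begin{proof}[Proof of Theorem \ref{thmB}]
As $\ell_0$ divides $N_0$ exactly once, $f$ has no complex multiplication. By \cite{NT}, $\Sym^{n-1}f$ is cuspidal automorphic. Its base change $\Pi$ to $K$ is cuspidal, because $V|_{G_K}$ is irreducible. Restriction from $\Q$ to $K$ is injective on cohomology, so it suffices to check the hypotheses of Theorem~\ref{thmA} for large $p$.

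At $\ell_0$, the representation $\Pi$ is the Steinberg representation, which has root number $(-1)^{n-1}=-1$. At the other non-split primes, its parameter has the form $\phi\oplus\phi^{c,\vee}$, so the root number is $1$. This gives \eqref{sgn}.

By \cite[Theorem 2.1]{Rib} and Dickson's classification, the residual image of $G_{K(\mu_p)}$ for $f$ contains a conjugate of $\SL_2(\FF_p)$. Under this group, $\Vb$ is absolutely irreducible and $\End(\Vb)$ is the sum of the simple modules $\Sym^{2i}$ with $0\le i<n$. Each of these has a non-zero vector fixed by a generator of the diagonal torus. As $n-1$ is odd, the eigenvalues of that generator on $\Vb$ are distinct and different from $1$. This gives (Im).

Let $w\mid N_0$. If $f$ is a twist of the Steinberg representation at $w$, then its monodromy is non-zero modulo almost all $\lambda$. This follows from level lowering \cite{Dia}, since there are only finitely many newforms of weight $k$ and bounded level. So in every case, over a fixed finite extension of $K_w$, the inertia invariants of $V$, $V(1)$ and $\End(V)(1)$ commute with reduction for large $p$. The Frobenius eigenvalues on these invariants are fixed algebraic numbers of negative weight. They are therefore not congruent to $1$ for large $p$. This gives (loc).

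If $a_p(f)\equiv0\bmod\lambda$, the constituents of $\Vb|_{G_{\Q_p}}$ are two-dimensional, since $n-1$ is odd and $p$ is large. Otherwise they are the characters $\omega^{(1+(k-1)j)/2}u^{-j}$ with $j$ odd and $|j|<n$, where $u$ is unramified and sends a Frobenius element to $a_p(f)$. One of these can equal $1$, $\omega$ or $\omega^2$ only if $(k-1)j\in\{-1,1,3\}$ and $u^j=1$. This would force $k\le4$ and $a_p(f)^3\equiv1$. Finally, $0$ and $-1$ are Hodge--Tate weights of $V$ only when $k=2$. This gives (dist).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
There are infinitely many linearly disjoint fields $K$ as in Theorem~\ref{thmB}. The primes that split in at least one of $t$ such fields have density $1-2^{-t}$. Letting $t\to\infty$ settles the case $k\ge6$.

For an elliptic curve, we must also discard the primes with $a_p\in\{0,1\}$ or $p\mid a_p^2+a_p+1$. The first kind have density zero \cite{Ser}. For the second kind, the Hasse bound gives $a_p^2+a_p+1=jp$ with $j\le5$ when $p$ is large. There are only $O(\sqrt x)$ such primes up to $x$.
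\end{proof}

\begin{thebibliography}{AGIKMS}
\bibitem[AG]{AG} H.~Atobe and W.~T.~Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. 210 (2017).
\bibitem[AGIKMS]{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.
\bibitem[BC1]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BC2]{BCsign} J.~Bella\"iche and G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem[BCGS]{BCGS} A.~Burungale, F.~Castella, G.~Grossi and C.~Skinner, \emph{Non-vanishing of Kolyvagin systems and Iwasawa theory}, arXiv:2312.09301.
\bibitem[Ca1]{Car1} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
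\bibitem[Ca2]{Car2} A.~Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem[Cas]{Cas} W.~Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes (1995).
\bibitem[CZ]{CZ} R.~Chen and J.~Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, arXiv:2103.07956.
\bibitem[CHT]{CHT} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[CLS1]{CLS1} J.~Coates, Z.~Liang and R.~Sujatha, \emph{The Tate--Shafarevich group for elliptic curves with complex multiplication}, J. Algebra 322 (2009).
\bibitem[CLS2]{CLS2} J.~Coates, Z.~Liang and R.~Sujatha, \emph{The Tate--Shafarevich group for elliptic curves with complex multiplication II}, Milan J. Math. 78 (2010).
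\bibitem[Di]{Dia} F.~Diamond, \emph{The refined conjecture of Serre}, in: Elliptic curves, modular forms and Fermat's last theorem, International Press (1995).
\bibitem[Du]{Dum} N.~Dummigan, \emph{On a conjecture of Watkins}, J. Th\'eor. Nombres Bordeaux 18 (2006).
\bibitem[EG]{EG} M.~Emerton and T.~Gee, \emph{A geometric perspective on the Breuil--M\'ezard conjecture}, J. Inst. Math. Jussieu 13 (2014).
\bibitem[GI]{GI} W.~T.~Gan and A.~Ichino, \emph{The Gross--Prasad conjecture and local theta correspondence}, Invent. Math. 206 (2016).
\bibitem[GQT]{GQT} W.~T.~Gan, Y.~Qiu and S.~Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).
\bibitem[Gu]{Gur} R.~Guralnick, \emph{Small representations are completely reducible}, J. Algebra 220 (1999).
\bibitem[GHTT]{GHTT} R.~Guralnick, F.~Herzig, R.~Taylor and J.~Thorne, \emph{Adequate subgroups}, J. Inst. Math. Jussieu 11 (2012), appendix.
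\bibitem[HD]{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[Ic]{Ich} A.~Ichino, \emph{On the Siegel--Weil formula for unitary groups}, Math. Z. 255 (2007).
\bibitem[KV]{KV} M.~Kashiwara and M.~Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).
\bibitem[Ki]{Kis} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Progr. Math. 253 (2006).
\bibitem[Ko]{Kol} V.~Kolyvagin, \emph{On the structure of Selmer groups}, Math. Ann. 291 (1991).
\bibitem[LW]{LW} J.~Lang and P.~Wake, \emph{A modular construction of unramified $p$-extensions of $\Q(N^{1/p})$}, Proc. Amer. Math. Soc. Ser. B 9 (2022).
\bibitem[LZ]{LZ} A.~Lei and L.~Zhao, \emph{Kolyvagin's conjecture at non-ordinary primes}, arXiv:2609.13088.
\bibitem[LTXZZ]{LTXZZ} Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang and X.~Zhu, \emph{On the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}, Invent. Math. 228 (2022).
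\bibitem[MaT]{MaT} B.~Mazur and J.~Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987).
\bibitem[Mi]{Min} A.~M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[M\oe]{Moe} C.~M\oe glin, \emph{Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. 233 (2007).
\bibitem[MT]{MT} C.~M\oe glin and M.~Tadi\'c, \emph{Construction of discrete series for classical $p$-adic groups}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Mok]{Mok} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[Ne]{Nek} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[NT]{NT} J.~Newton and J.~Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).
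\bibitem[OAI]{OAI} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint (2026), github.com/openai/math.
\bibitem[Ri]{Rib} K.~Ribet, \emph{On $l$-adic representations attached to modular forms II}, Glasgow Math. J. 27 (1985).
\bibitem[Sa]{Sav} D.~Savitt, \emph{On a conjecture of Conrad, Diamond, and Taylor}, Duke Math. J. 128 (2005).
\bibitem[Se]{Ser} J.-P.~Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981).
\bibitem[SU]{SU} C.~Skinner and E.~Urban, \emph{Sur les d\'eformations $p$-adiques de certaines repr\'esentations automorphes}, J. Inst. Math. Jussieu 5 (2006).
\bibitem[Zh]{Zha} W.~Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. 2 (2014).
\end{thebibliography}
\end{document}
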